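# The symmetric Gaussian problem for sets of measure one half

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a symmetric set of Gaussian measure $1/2$ has noise stability at most $\frac14+\frac1{2\pi}\arcsin\rho^2$, for every correlation $\rho$ and in every dimension. Centered balls approach this value as the dimension grows. This settles the dimension free form of the symmetric Gaussian problem of Chakrabarti–Regev and O'Donnell in the balanced case, and gives a Majority is Stablest theorem for even functions. The main step is a Hamilton–Jacobi argument, which turns an isoperimetric estimate that is sharp at a single mass into a sharp estimate for the noise stability. The isoperimetric estimate is deduced from Viana's theorem on projective spaces, which is quoted and not reproved.

## 1. Introduction

Half-spaces solve two extremal problems in Gauss space. Among sets of given measure they have the least perimeter [Bo1, ST] and the largest noise stability [Bo2]. Both results have dimension free quantitative versions [MN, El]. For the perimeter the sharp one is due to Barchiesi, Brancolini and Julin [BBJ], who showed that the deficit controls linearly the gap between the barycenter of a set and that of a half-space. This gap is largest when the barycenter vanishes, as it does for *symmetric* sets, $E=-E$. One then wants to know what replaces the half-space.

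For the perimeter the question goes back to Barthe [Ba], and the expected minimizers are round cylinders and their complements [He2]. Barchiesi and Julin [BJ] confirmed this for masses close to $0$ or $1$. Milman [Mi] recently confirmed it in the plane, building on [BCJ].

For the noise stability the question was raised by Chakrabarti and Regev [CR]. It appears in O'Donnell's list [OD] as the *symmetric Gaussian problem*, with a ball and the complement of a ball as the proposed extremal pair. Heilman [He1] obtained a positive result on the line for small correlations, and showed that for some masses balls are not optimal in higher dimension. We know of no published sharp bound valid for all correlations.

In this paper we obtain such a bound for sets of measure $1/2$.

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$. Let $X,Y$ be jointly Gaussian, each with law $\gamma$, and with $\mathbb E X_iY_j=\rho\,\delta_{ij}$. If $\gamma(A)=\gamma(B)=1/2$, Borell's theorem reads
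$$\Big|\mathbb P(X\in A,\,Y\in B)-\frac14\Big|\le\frac1{2\pi}\arcsin|\rho| .$$
The proposal of [CR, OD], in the limit of large dimension, becomes the following.

**Conjecture.** *If $A$ and $B$ are also symmetric, then $|\rho|$ may be replaced by $\rho^2$.*

Our main result is the functional form of this statement.

**Main Theorem.** *Let $n\ge1$ and $\rho\in[-1,1]$. If $f_1,f_2:\mathbb R^n\to[-1,1]$ are even and have zero Gaussian mean, then*
$$|\mathbb E f_1(X)f_2(Y)|\le\frac2\pi\arcsin\rho^2 .$$
*In particular, symmetric sets $A,B$ of measure $1/2$ satisfy*
$$\Big|\mathbb P(X\in A,\,Y\in B)-\frac14\Big|\le\frac1{2\pi}\arcsin\rho^2. \tag{1}$$

Remark 1 shows that (1) is optimal for every $\rho$. We do not identify the extremal sets in a fixed dimension, and we do not treat other masses. Corollary 1 gives the counterpart on the discrete cube.

We normalize the Gaussian perimeter as
$$P_\gamma(E):=(2\pi)^{-n/2}\int_{\partial^*E}e^{-|x|^2/2}\,d\mathcal H^{n-1}.$$
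The core of the paper is the following passage from the perimeter to the noise stability.

**Theorem 1.** *Let $c\in(0,1]$. Assume that every symmetric set $E$, in every dimension, satisfies*
$$P_\gamma(E)\ge\frac c{\sqrt\pi}\Big(1-\pi^2\big(\gamma(E)-\tfrac12\big)^2\Big). \tag{2}$$
*Then, for every even $f:\mathbb R^n\to[-1,1]$ with zero mean and every $\rho\in[0,1]$,*
$$1-\mathbb E f(X)f(Y)\ge\frac{2c}\pi\arccos\rho^2 .$$

Proposition 1 establishes (2) with $c=1$. At mass $1/2$ this says that symmetry increases the least perimeter by a factor $\sqrt2$, where [BBJ] gives the factor $1+1/(24\pi)$.

Proposition 1 rests on one deep external result, Viana's solution of the isoperimetric problem in real projective spaces [Vi]. We use it as published and have not been able to verify its proof independently. Since [Mi] regards the Gaussian analogue as open, we have isolated its role. It enters only in Proposition 1, and through it in the Main Theorem and Corollary 1. Theorem 1 does not depend on it. By Lemma 1, the conjecture on round cylinders would also give (2) with $c=1$.

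Section 2 collects the results we quote and Section 3 describes the method. Section 4 contains the isoperimetric estimates and Section 5 the proofs of the theorems.

## 2. Notation and preliminaries

Let $\varphi$ and $\Phi$ be the standard Gaussian density and distribution function on $\mathbb R$, and let $I:=\varphi\circ\Phi^{-1}$. Then $II''=-1$, and
$$\sqrt{2\pi}\,I(v)\ge1-4\big(v-\tfrac12\big)^2,\qquad v\in[0,1]. \tag{3}$$
Indeed, the difference of the two sides is symmetric about $1/2$. It vanishes at $0$, and it vanishes together with its derivative at $1/2$. Its second derivative $8-\sqrt{2\pi}/I$ is increasing on $(0,1/2)$, so on this interval the difference is first concave and then convex.

We write $T_\rho f(x):=\mathbb E[f(Y)\mid X=x]$. For $\rho\in[0,1]$ this operator is symmetric and non-negative on $L^2(\gamma)$, and it preserves even functions. The semigroup $T_{e^{-t}}$ has generator $L=\Delta-x\cdot\nabla$.

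For $r\in[0,1)$ let $N_r(h,s)$ be the joint distribution function of two standard Gaussian variables with correlation $r$. With
$$g:=\frac{h-rs}{\sqrt{1-r^2}},\qquad \tilde g:=\frac{s-rh}{\sqrt{1-r^2}},$$
one has $\varphi(h)\varphi(\tilde g)=\varphi(s)\varphi(g)$ and
$$\partial_hN_r=\varphi(h)\Phi(\tilde g),\qquad \partial_sN_r=\varphi(s)\Phi(g),\qquad \partial_rN_r=\frac{\varphi(s)\varphi(g)}{\sqrt{1-r^2}}. \tag{4}$$

We shall use three known results.

* **Viana [Vi].** In the round projective space $\mathbb{RP}^N$, the least perimeter among sets of a given volume is attained by a tubular neighborhood of a projective subspace $\mathbb{RP}^q$, for some $0\le q\le N-1$.
* **Berg–Pedersen [BP].** Let $m(\alpha)$ be the median of the gamma distribution with shape $\alpha$ and unit scale. Then $m(\alpha)-\alpha$ decreases to $-1/3$. Since $m(1)=\log2$,
$$\alpha-\tfrac13<m(\alpha)\le\alpha-1+\log2\qquad\text{for }\alpha\ge1. \tag{5}$$
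* **Stirling's formula.** For $z>0$ one has $\Gamma(z)=\sqrt{2\pi}\,z^{z-1/2}e^{-z+\mu(z)}$, where $\frac1{12z}-\frac1{360z^3}<\mu(z)<\frac1{12z}$.

## 3. Overview of the proof

In high dimension, centered balls have perimeter close to $\sqrt2\,I(v)$, where $v$ is their mass. If this were a lower bound for all symmetric sets, one could compare the level sets of $T_\rho f$ with balls by the usual rearrangement for parabolic equations. But it is not a lower bound: the perimeter of a wide slab is asymptotic to $I(v)$. The estimate (2) is sharp only at $v=1/2$, whereas the level sets of $T_\rho f$ have all possible masses.

We therefore do not estimate level sets separately. Write $\frac12(1+T_{e^{-t}}f)=\Phi(h)$ and consider
$$\Psi(t,r,v):=\int N_r\big(h,\Phi^{-1}(v)\big)\,d\gamma .$$
The function $N_r$ is the one used by Mossel and Neeman [MN] to prove Borell's theorem. Here its second argument is a constant, and $r$ varies along with $t$, as the exponent does in Gross's proof of hypercontractivity [Gr].

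The derivatives of $\Psi$ encode the mass and the perimeter of a single symmetric set in higher dimension, and that mass is $\partial_v\Psi$. Hence (2) becomes a *first order* differential inequality for $\Psi$. Along $v=1/2$ there is a characteristic on which the mass stays equal to $1/2$, so nothing is lost on it.

The loss in (2) at other masses could affect this characteristic only after neighboring ones focus on it. An explicit barrier shows that this does not happen for $r\le1/\sqrt2$. At $r=1/\sqrt2$ and $v=1/2$, the function $\Psi$ is an affine function of the noise stability.

## 4. Isoperimetric estimates

For an integer $k\ge0$ let
$$p_k(R):=\frac{R^ke^{-R^2/2}}{2^{(k-1)/2}\,\Gamma(\frac{k+1}2)},\qquad R>0.$$
Let $F_k$ be the distribution function of this density, and put $J_k:=p_k\circ F_k^{-1}$. Thus $J_k(v)$ is the perimeter of the centered ball of mass $v$ in $\mathbb R^{k+1}$, and of any cylinder over it. We also set $J_\infty:=\sqrt2\,I$.

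**Lemma 1.** *For every $k\in\{0,1,\dots,\infty\}$ and $v\in(0,1)$,*
$$\sqrt\pi\,J_k(v)\ge1-3\pi\big(v-\tfrac12\big)^2 .$$

*Proof.* The case $k=\infty$ follows from (3). Let $k$ be finite and write $J=J_k$. At $v=F_k(R)$ we have
$$J'=\frac kR-R,\qquad JJ''=-1-\frac k{R^2}. \tag{6}$$
Let $R_0$ be the median of $p_k$. Set $\Lambda:=R_0-k/R_0$ and $y(\xi):=\sqrt\pi\,J(\frac12+\xi)$.

**Step 1.** We claim that
$$R_0^2>k\qquad\text{and}\qquad y(0)\ge1+\Lambda^2/7. \tag{7}$$
If $k=0$, then $\Lambda^2=R_0^2=\Phi^{-1}(3/4)^2<1/2$. Hence $y(0)>\sqrt2\,e^{-1/4}>1+1/14$.

If $k\ge1$, then $R_0^2/2=m(\frac{k+1}2)$, and (5) gives $0<R_0^2-k\le2\log2-1$. Therefore $(R_0^2-k)^2<0.15$ and $\Lambda^2<0.15/k$. The duplication formula and Stirling's formula yield
$$\log\big(\sqrt\pi\,p_k(\sqrt k)\big)=\mu(k/2)-\mu(k)>\frac1{12k}-\frac1{45k^3}\ge\frac{11}{180k}.$$
Using $\log(1+z)\ge z-z^2/2$ for $z\ge0$, we also get
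$$\log\frac{p_k(R_0)}{p_k(\sqrt k)}\ge-\frac{(R_0^2-k)^2}{4k}>-\frac{0.0375}k .$$
Adding the two estimates gives $\log y(0)>0.0236/k>\Lambda^2/7$, which proves (7).

**Step 2.** Let $\xi\ge0$. By concavity and (7), $y(\xi)\ge1-2\xi$. This is at least $1-3\pi\xi^2$ when $\xi\ge3/14$.

For $0\le\xi\le3/14$, (6) and (7) give
$$y''\ge-\frac{2\pi}y\ge-\frac{2\pi}{1-2\xi}\ge-2\pi\Big(1+\frac72\xi\Big).$$
Since $y'(0)=-\sqrt\pi\Lambda$, integrating twice we obtain
$$y(\xi)\ge1+\frac{\Lambda^2}7-\sqrt\pi\,\Lambda\xi-\frac{5\pi}4\xi^2\ge1-3\pi\xi^2 .$$
The last step is Young's inequality.

**Step 3.** Let $v\le1/2$ and $v_*:=F_k(\sqrt k)$. On $[v_*,1/2]$ the function $J$ decreases, so $\sqrt\pi J\ge1$ there.

If $k\ge1$, then $JJ''\le-2$ on $(0,v_*)$, while $J_\infty J_\infty''=-2$. Moreover $J\ge J_\infty$ at both endpoints. At a negative interior minimum of $J-J_\infty$ we would have
$$(J-J_\infty)''\le-\frac2J+\frac2{J_\infty}<0,$$
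which is impossible. Thus $J\ge J_\infty$ on $[0,v_*]$, and (3) concludes the proof. ∎

We now pass from projective space to Gauss space by the classical limit used in [Bo1, ST].

**Proposition 1.** *Inequality (2) holds with $c=1$ for every symmetric set $E\subset\mathbb R^n$.*

*Proof.* We may assume that $P_\gamma(E)<\infty$ and $v:=\gamma(E)\in(0,1)$. Let $S_N\subset\mathbb R^{N+1}$ be the sphere of radius $\sqrt N$ with its uniform probability measure. Let $\Pi$ be the projection on the first $n$ coordinates. For $N>n+1$ the image measure has the continuous density
$$\varrho_N(x)=c_N\big(1-|x|^2/N\big)_+^{(N-n-1)/2}.$$
These densities converge pointwise to the Gaussian density and are bounded by a fixed multiple of it.

The set $S_N\cap\Pi^{-1}(E)$ is symmetric. Denote its measure by $v_N$ and its normalized perimeter by $P_N$. Then $v_N\to v$. Since $\Pi$ is $1$-Lipschitz, mollifying $\chi_E$ and using lower semicontinuity gives $P_N\le\int_{\partial^*E}\varrho_N\,d\mathcal H^{n-1}$. Hence
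$$\limsup_{N\to\infty}P_N\le P_\gamma(E).$$

Normalized volume and perimeter are unchanged by the antipodal quotient. Viana's theorem therefore gives integers $p,q\ge0$, with $p+q=N-1$, such that $P_N\ge\psi_N(\ell_N)$. Here $\psi_N$ is the probability density on $(0,\pi\sqrt N/2)$ proportional to
$$\sin^p(\ell/\sqrt N)\,\cos^q(\ell/\sqrt N),$$
and $\ell_N$ is its quantile of order $v_N$.

Reflecting the interval exchanges $p$ with $q$, and $v_N$ with $1-v_N$. Along a subsequence we may thus assume that $p\le q$ and that the order of the quantile tends to some $v'\in\{v,1-v\}$. We may also assume that one of the following cases occurs.

* *The exponent $p$ equals a constant $k$.* Then suitable multiples of $\psi_N$ converge locally uniformly to $p_k$.
* *The exponent $p$ tends to infinity.* The mode $\tau_N$ of $\psi_N$ satisfies $\sin^2(\tau_N/\sqrt N)=p/(N-1)$, so $\sqrt p\le\tau_N\le\pi\sqrt N/4$. It follows that
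$$-(\log\psi_N)''(\ell)=\frac1N\Big(\frac p{\sin^2(\ell/\sqrt N)}+\frac q{\cos^2(\ell/\sqrt N)}\Big)\longrightarrow2,$$
uniformly for bounded $\ell-\tau_N$. Hence $\psi_N(\tau_N+\ell)/\psi_N(\tau_N)\to e^{-\ell^2}$ locally uniformly.

In both cases log-concavity provides a common exponential bound on the tails. So the normalizing constants and the (recentered) quantiles converge as well. We conclude that $\psi_N(\ell_N)\to J_k(v')$ for some $k\le\infty$. The claim follows from Lemma 1, because $3\pi<\pi^2$. ∎

The next lemma is a version of Bobkov's inequality [Bob] for even functions. It is obtained, as in [BM], by applying the isoperimetric inequality to a subgraph. The only change is that the vertical variable is the norm of a vector in high dimension, which keeps the subgraph symmetric.

**Lemma 2.** *Assume (2) in every dimension. If $g:\mathbb R^n\to\mathbb R$ is even, smooth, bounded and Lipschitz, then*
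$$\int\varphi(g)\sqrt{2+|\nabla g|^2}\,d\gamma\ge\frac c{\sqrt\pi}\Big(1-\pi^2\Big(\int\Phi(g)\,d\gamma-\frac12\Big)^2\Big)_+ .$$

*Proof.* For large $m$ consider the smooth symmetric set
$$E_m:=\big\{(x,z)\in\mathbb R^n\times\mathbb R^m:\ |z|<\sqrt m+g(x)/\sqrt2\big\}.$$
Let $\varphi_m$ and $\Phi_m$ be the density and the distribution function of $\sqrt2(|Z|-\sqrt m)$, where $Z$ is standard Gaussian in $\mathbb R^m$. Integrating in polar coordinates in $z$ gives
$$\gamma(E_m)=\int\Phi_m(g)\,d\gamma,\qquad P_\gamma(E_m)=\int\varphi_m(g)\sqrt{2+|\nabla g|^2}\,d\gamma .$$
By Stirling's formula, $\varphi_m\to\varphi$ and $\Phi_m\to\Phi$ locally uniformly. Apply (2) to $E_m$ and let $m\to\infty$. ∎

## 5. Noise stability estimates

*Proof of Theorem 1.* The cases $\rho=0$ and $\rho=1$ are trivial, so we write $\rho=e^{-2t_0}$ with $t_0>0$. We may replace $f$ by $(1-\delta)T_{1-\delta}f$ and let $\delta\to0$ at the end. Thus we assume that $f$ is smooth, has bounded derivatives, and satisfies $\sup|f|<1$. We divide the proof into four steps.

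**Step 1.** We express the noise stability through $\Psi$. Define $u$ and $h$ by
$$u(t,\cdot):=\tfrac12\big(1+T_{e^{-t}}f\big)=\Phi\big(h(t,\cdot)\big).$$
Then $\partial_tu=Lu$ and $\int u\,d\gamma=1/2$. The function $h$ is even in $x$, smooth and bounded, with bounded spatial derivatives. On the compact set
$$K:=[0,t_0]\times[0,1/\sqrt2]\times[0,1]$$
define
$$\Psi(t,r,v):=\int N_r\big(h(t,x),s\big)\,d\gamma(x),\qquad s=\Phi^{-1}(v),$$
with $\Psi=v/2$ for $v\in\{0,1\}$. This function is continuous on $K$ and of class $C^1$ where $0<v<1$.

Since $N_0(h,s)=\Phi(h)\Phi(s)$ and $N_r$ increases with $r$,
$$\Psi\ge v/2\qquad\text{on }K. \tag{8}$$
By (4), $N_{1/\sqrt2}(h,0)=\int_{-\infty}^h\varphi(z)\Phi(-z)\,dz=u-u^2/2$. Moreover $\int(T_{e^{-t_0}}f)^2\,d\gamma=\mathbb Ef(X)f(Y)$. Therefore
$$\Psi\big(t_0,\tfrac1{\sqrt2},\tfrac12\big)=\frac14+\frac18\big(1-\mathbb Ef(X)f(Y)\big). \tag{9}$$

**Step 2.** We derive the differential inequality. Let $0<v<1$, and let $g,\tilde g$ be as in Section 2, with $h=h(t,x)$. From (4),
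$$\Psi_v=\int\Phi(g)\,d\gamma,\qquad \Psi_r=\frac{I(v)}{\sqrt{1-r^2}}\int\varphi(g)\,d\gamma>0 .$$
Using (4) again and integrating by parts, we find
$$\begin{aligned}\Psi_t=\int\Phi(\tilde g)\,Lu\,d\gamma&=\frac r{\sqrt{1-r^2}}\int\varphi(\tilde g)\varphi(h)|\nabla h|^2\,d\gamma\\&=r\sqrt{1-r^2}\,I(v)\int\varphi(g)|\nabla g|^2\,d\gamma\ \ge\ 0 .\end{aligned}$$
Consequently
$$\Psi_r\big(\Psi_t+2r(1-r^2)\Psi_r\big)=r\,I(v)^2\int\varphi(g)\,d\gamma\int\varphi(g)\big(2+|\nabla g|^2\big)\,d\gamma .$$
The function $g$ satisfies the assumptions of Lemma 2. By the Cauchy–Schwarz inequality and that lemma,
$$\Psi_r\big(\Psi_t+2r(1-r^2)\Psi_r\big)\ge\frac{c^2r}\pi\,I(v)^2\Big(1-\pi^2\big(\Psi_v-\tfrac12\big)^2\Big)_+^2 . \tag{10}$$

**Step 3.** We construct the barrier. Set
$$\xi:=v-\tfrac12,\qquad \sigma:=\sqrt{1-e^{-4t}},\qquad \theta:=\arcsin(r\sigma).$$
On $K$ we have $0\le\theta<\pi/4$. For $t>0$,
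$$\theta_r=\frac\sigma{\cos\theta},\qquad \theta_t=\frac{2r(1-\sigma^2)}{\sigma\cos\theta}.$$
Since $\cos^2\theta=1-r^2\sigma^2$, it follows that
$$\theta_r\big(\theta_t+2r(1-r^2)\theta_r\big)=2r. \tag{11}$$
Define
$$U(\theta,\xi):=\frac\theta{2\pi}-\frac{\tan2\theta}\pi\,\xi^2 .$$
Then $U\le0$ if $\theta=0$ or $|\xi|=1/2$, and
$$U_\theta=\frac1{2\pi}\big(1-4\xi^2-4\xi^2\tan^22\theta\big),\qquad \pi^2U_\xi^2=4\xi^2\tan^22\theta. \tag{12}$$

**Step 4.** We prove that
$$\Psi\ge\frac v2+c\,U(\theta,\xi)\qquad\text{on }K. \tag{13}$$
If (13) fails, then for some $\varepsilon>0$ the function
$$W:=\Psi-\frac v2-c\,U+\varepsilon r$$
has a negative minimum on $K$. By (8), $U>0$ at a minimum point. Hence $t>0$, $r>0$ and $0<v<1$ there.

At this point $W_t\le0$, $W_r\le0$ and $W_v=0$. This includes the possibilities $t=t_0$ and $r=1/\sqrt2$. Thus
$$0\le\Psi_t\le c\,U_\theta\theta_t,\qquad 0<\Psi_r<c\,U_\theta\theta_r,\qquad \Psi_v-\tfrac12=c\,U_\xi .$$
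In particular $U_\theta>0$. Inserting these relations in (10) and using (11), we obtain
$$2r\,c^2U_\theta^2>\frac{c^2r}\pi\,I(v)^2\big(1-\pi^2c^2U_\xi^2\big)_+^2 .$$
We take square roots and use $c\le1$, (3) and (12). This gives
$$U_\theta>\frac1{2\pi}\big(1-4\xi^2\big)\big(1-4\xi^2\tan^22\theta\big)_+\ge\frac1{2\pi}\big(1-4\xi^2-4\xi^2\tan^22\theta\big)=U_\theta ,$$
a contradiction. So (13) holds.

Finally, at $t=t_0$ and $r=1/\sqrt2$ we have $\cos2\theta=e^{-4t_0}=\rho^2$. Combining (9) with (13) at $v=1/2$ gives
$$\frac18\big(1-\mathbb Ef(X)f(Y)\big)\ge\frac{c\,\theta}{2\pi}=\frac c{4\pi}\arccos\rho^2 ,$$
which is the claim. ∎

*Proof of the Main Theorem.* Since $f_2$ is even, we may replace $Y$ by $-Y$ and assume $\rho\ge0$. Proposition 1 and Theorem 1 give
$$\int f_i\,T_\rho f_i\,d\gamma\le1-\frac2\pi\arccos\rho^2=\frac2\pi\arcsin\rho^2,\qquad i=1,2.$$
The operator $T_\rho$ is non-negative, so by Cauchy–Schwarz the same bound holds for $|\int f_1T_\rho f_2\,d\gamma|$. For (1), take $f_1=2\chi_A-1$ and $f_2=2\chi_B-1$. ∎

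**Remark 1.** Estimate (1) is optimal. Let $A_n\subset\mathbb R^n$ be the centered ball of measure $1/2$. By the central limit theorem, the pair
$$(2n)^{-1/2}\big(|X|^2-n,\ |Y|^2-n\big)$$
converges in law to a pair of standard Gaussian variables with correlation $\rho^2$. Sheppard's formula then gives
$$\mathbb P(X\in A_n,\,Y\in A_n)\to\frac14+\frac1{2\pi}\arcsin\rho^2,\qquad \mathbb P(X\in A_n,\,Y\notin A_n)\to\frac14-\frac1{2\pi}\arcsin\rho^2 .$$

**Remark 2.** Without [Vi], Ledoux's argument [Le] gives (2) with $c=\sqrt2\,\pi/(\pi+2)>0.86$. Let $E$ be symmetric with mass $v$, and set $S(\rho):=\int\chi_ET_\rho\chi_E\,d\gamma-v^2$. The Hermite expansion of $\chi_E$ has no linear part, so $2S\le\rho S'$. Integration by parts and the bound $|\nabla T_\rho\chi_E|\le\rho/\sqrt{2\pi(1-\rho^2)}$ give $S'\le P_\gamma(E)/\sqrt{2\pi(1-\rho^2)}$. Therefore
$$v(1-v)=S\big(\tfrac1{\sqrt2}\big)+\int_{1/\sqrt2}^1S'\,d\rho\le\frac{P_\gamma(E)}{\sqrt{2\pi}}\Big(\frac12+\frac\pi4\Big).$$
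So Viana's theorem is needed only to raise $c$ from this value to $1$.

We conclude with the discrete cube. For $f:\{-1,1\}^n\to[-1,1]$ let
$$\mathrm{Stab}_\rho(f):=\sum_S\rho^{|S|}\hat f(S)^2,\qquad \mathrm{Inf}_i(f):=\sum_{S\ni i}\hat f(S)^2 .$$

**Corollary 1.** *For every $\rho\in[0,1)$ and $\varepsilon>0$ there is $\tau>0$ such that every even $f:\{-1,1\}^n\to[-1,1]$ with zero mean and $\max_i\mathrm{Inf}_i(f)\le\tau$ satisfies*
$$\mathrm{Stab}_\rho(f)\le\frac2\pi\arcsin\rho^2+\varepsilon .$$
*The constant is approached by the majority of $x_1x_2,\,x_3x_4,\dots,x_{2m-1}x_{2m}$, as the odd integer $m$ tends to infinity.*

*Proof.* We follow the proof of Majority is Stablest in [MOO]. Choose $\eta\in(0,1)$ with $\sup_d\rho^d\big(1-(1-\eta)^{2d}\big)\le\varepsilon/2$, and let
$$Q(x):=\sum_S(1-\eta)^{|S|}\hat f(S)\prod_{i\in S}x_i .$$
Then $\mathrm{Stab}_\rho(f)\le\int Q\,T_\rho Q\,d\gamma+\varepsilon/2$.

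On the cube, $Q$ takes values in $[-1,1]$. The invariance principle [MOO, Theorem 3.20] then gives $\int\mathrm{dist}(Q,[-1,1])^2\,d\gamma\le\delta^2$, where $\delta=\delta(\tau,\eta)\to0$ as $\tau\to0$, uniformly in $n$.

Let $F$ be the truncation of $Q$ to $[-1,1]$ and let $a$ be its Gaussian mean. Then $F$ is even and $|a|\le\delta$. The function $(F-a)/(1+\delta)$ satisfies the assumptions of the Main Theorem, and its distance from $Q$ in $L^2(\gamma)$ is at most $3\delta$. Taking $\tau$ small proves the estimate.

For the example, the products $x_{2j-1}x_{2j}$ are independent uniform bits, and under the noise each has correlation $\rho^2$. The claim follows from the central limit theorem and Sheppard's formula. ∎

## References

[Ba] F. Barthe, An isoperimetric result for the Gaussian measure and unconditional sets, *Bull. London Math. Soc.* 33 (2001).

[BBJ] M. Barchiesi, A. Brancolini, V. Julin, Sharp dimension free quantitative estimates for the Gaussian isoperimetric inequality, *Ann. Probab.* 45 (2017).

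[BCJ] M. Barchiesi, F. Cagnetti, V. Julin, Double-arc rearrangement and the symmetric isoperimetric problem in Gauss space, arXiv:2610.15133.

[BJ] M. Barchiesi, V. Julin, Symmetry of minimizers of a Gaussian isoperimetric problem, *Probab. Theory Related Fields* 177 (2020).

[BM] F. Barthe, B. Maurey, Some remarks on isoperimetry of Gaussian type, *Ann. Inst. H. Poincaré Probab. Statist.* 36 (2000).

[Bob] S. G. Bobkov, An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space, *Ann. Probab.* 25 (1997).

[Bo1] C. Borell, The Brunn–Minkowski inequality in Gauss space, *Invent. Math.* 30 (1975).

[Bo2] C. Borell, Geometric bounds on the Ornstein–Uhlenbeck velocity process, *Z. Wahrsch. Verw. Gebiete* 70 (1985).

[BP] C. Berg, H. L. Pedersen, The Chen–Rubin conjecture in a continuous setting, *Methods Appl. Anal.* 13 (2006).

[CR] A. Chakrabarti, O. Regev, An optimal lower bound on the communication complexity of Gap-Hamming-Distance, *SIAM J. Comput.* 41 (2012).

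[El] R. Eldan, A two-sided estimate for the Gaussian noise stability deficit, *Invent. Math.* 201 (2015).

[Gr] L. Gross, Logarithmic Sobolev inequalities, *Amer. J. Math.* 97 (1975).

[He1] S. Heilman, Low correlation noise stability of symmetric sets, *J. Theoret. Probab.* 34 (2021).

[He2] S. Heilman, Symmetric convex sets with minimal Gaussian surface area, *Amer. J. Math.* 143 (2021).

[Le] M. Ledoux, A simple analytic proof of an inequality by P. Buser, *Proc. Amer. Math. Soc.* 121 (1994).

[Mi] E. Milman, The symmetric Gaussian isoperimetric problem in the plane, arXiv:2611.12456.

[MN] E. Mossel, J. Neeman, Robust optimality of Gaussian noise stability, *J. Eur. Math. Soc.* 17 (2015).

[MOO] E. Mossel, R. O'Donnell, K. Oleszkiewicz, Noise stability of functions with low influences: invariance and optimality, *Ann. of Math.* 171 (2010).

[OD] R. O'Donnell, Open problems in analysis of Boolean functions, arXiv:1204.6447.

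[ST] V. N. Sudakov, B. S. Tsirelson, Extremal properties of half-spaces for spherically invariant measures, *J. Soviet Math.* 9 (1978).

[Vi] C. Viana, Isoperimetry and volume preserving stability in real projective spaces, *J. Differential Geom.* 125 (2023).
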